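\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\begin{document}

\begin{center}
\textbf{\large Idempotents and Changes of Variable\\ for Fourier
Multipliers of Weak Type}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quotation}
{\small \textsc{Abstract.} We find all idempotent Fourier
multipliers of weak type $(1,1)$ on $\mathbb R^d$ and $\mathbb
T^d$: they are finite linear combinations of a constant and
symbols of one-dimensional Hilbert transforms, continuous or
discrete. The same description holds as soon as the $L^p$ norms
of the projection are $o(p^{3/2})$, $p\to\infty$. The proof rests
on a strengthening of Cohen's idempotent theorem, in which
boundedness of these norms is replaced by the condition
$o(p^{1/2})$. We also obtain a weak type form of the
Beurling--Helson theorem on changes of variable. The exponents
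$1/2$ and $3/2$ are sharp.

}
\end{quotation}

\quad

\begin{center}
\textbf{1. Introduction}
\end{center}

Which translation-invariant projections are of weak type $(1,1)$?
If one asks for boundedness on $L^1$ instead, the answer is the
idempotent theorem, proved by Helson [12] for the circle and by
Cohen [5] in general. It says that the indicator of a subset of a
discrete Abelian group is the Fourier transform of a measure if
and only if the set belongs to the coset ring, i.e., to the
Boolean algebra generated by the cosets of subgroups. On
$L^1(\mathbb R^d)$ and $l^1(\mathbb Z^d)$ only the trivial
invariant projections are bounded. Kolmogorov's theorem on
conjugate functions shows that the weak type inequality admits
more.

The counterpart of the idempotent theorem for changes of variable
is due to Beurling and Helson [1]: a continuous self-mapping
$\varphi$ of $\mathbb T=\mathbb R/2\pi\mathbb Z$ is linear if the
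functions $e^{in\varphi}$, $n\in\mathbb Z$, are bounded in the
Wiener algebra $A(\mathbb T)$. Both theorems have quantitative
forms in terms of the Wiener norm; see [9] for the first, and the
recent proof of Kahane's conjecture by Ohrysko [22] for the
second.

Let $\Gamma$ be $\mathbb R^d$, $\mathbb T^d$ or a discrete
Abelian group, and let $G$ be its dual. To $m\in L^\infty(\Gamma)$
we assign the operator $Q$ on $L^2(G)$ given by
$\widehat{Qf}=m\widehat f$. We write $\|m\|_{M_p}$ for the norm of
$Q$ on $L^p(G)$, and $M_p(\Gamma)$ for the algebra of those $m$
for which it is finite. The class $M_1^{weak}(\Gamma)$ consists of
those $m$ for which, with some $K$,
$$
\mathrm{mes}\{|Qf|>\lambda\}\leq K\|f\|_{L^1}/\lambda,
\qquad \lambda>0,\quad f\in L^1\cap L^2(G).
\eqno(1)
$$

In the algebras $M_p$, $1<p<\infty$, most of the classical
rigidity is lost. Littlewood--Paley theory yields idempotents with
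infinite, and even perfect, sets of discontinuities ([24], [11]).
Lebedev and Olevskii [19] showed that a suitable homeomorphism
brings any bounded continuous function into all these algebras at
once. What rigidity remains for $p\neq2$ is expressed by
Fefferman's theorem on the ball [7] and by two earlier theorems of
Lebedev and Olevskii. An idempotent of $M_p(\mathbb R^d)$ is
locally constant off a closed null set [17], and a phase $\varphi$
with $\|e^{in\varphi}\|_{M_p}=O(1)$ is locally linear off such a
set [18].

In [19, Sec.~5] these authors draw attention to the class
$M_1^{weak}$, which lies between $M_1$ and
$\bigcap_{1<p<\infty}M_p$. They also point out that the theorem of
[18] is a partial converse to the fact that piecewise linear
phases have bounded powers in $M_p$. Weak type projections on
compact groups were considered by Kwapie\'n and Pe\l czy\'nski
[15] under the name of Marcinkiewicz sets. As far as we know, such
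projections have not been described before, even on
$l^1(\mathbb Z)$.

Here we describe the idempotents of $M_1^{weak}(\mathbb R^d)$ and
$M_1^{weak}(\mathbb T^d)$, and the continuous phases on $\mathbb
T^d$ whose powers are bounded in $M_1^{weak}$. In both problems
the weak type condition turns out to be equivalent to a much
weaker looking condition on the growth of the $M_p$ norms. The
method is to pass from a multiplier to the function formed by its
jumps. This gains a factor $p$ in the norm, and to the function
of jumps we apply a new form of Cohen's theorem.

The results are stated in Section 2. Section 3 collects the known
facts that we use, and Section 4 gives the proofs. In Section 5 we
show that the results are sharp and list some questions.

\quad

\begin{center}
\textbf{2. Statement of Results}
\end{center}

We call a function \emph{simple} if it takes finitely many values.
The symbols $o$ and $O$ refer to $p\to\infty$; by duality this is
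the same as letting the exponent tend to $1$.

\quad

\textsc{Theorem 1.} \emph{Let $m$ be a simple function on a
discrete Abelian group $\Gamma$. If $\|m\|_{M_p}=o(p^{1/2})$, then
every level set of $m$ belongs to the coset ring of $\Gamma$. In
particular, $m$ is the Fourier transform of a measure.}

\quad

Let $\{s\}$ be the fractional part of $s$. By \emph{elementary
functions} on $\mathbb R^d$ we mean the functions
$\mathrm{sign}\,\ell(t)$ and $\{\ell(t)\}$, where $\ell$ is real,
affine and nonconstant. The elementary functions on $\mathbb T^d$
are the $\{\ell(t)\}$ with $\ell(t)=(k,t)/2\pi+b$, where
$k\in\mathbb Z^d\setminus\{0\}$ and $b\in\mathbb R$.

\quad

\textsc{Theorem 2.} \emph{Let $m$ be a measurable simple function
on $\Gamma=\mathbb R^d$ or $\mathbb T^d$. The following conditions
are equivalent:}

(i) \emph{$m\in M_1^{weak}(\Gamma)$;}

(ii) \emph{$\|m\|_{M_p}=o(p^{3/2})$;}

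(iii) \emph{$m$ coincides almost everywhere with a finite linear
combination of a constant and elementary functions.}

\quad

Thus a subset of $\mathbb T$, or a bounded subset of $\mathbb R$,
defines a projection of weak type $(1,1)$ exactly when it is, up
to a null set, a finite union of intervals. The jump of a function
of the form (iii) is constant along every hyperplane. Hence for
$d\geq2$ no bounded set of positive measure in $\mathbb R^d$
defines such a projection. Corners, however, can occur: the
function $\{s\}+\{t\}-\{s+t\}$ is the indicator of a periodic
family of triangles.

\quad

\textsc{Theorem 3.} \emph{Let $\varphi\colon\mathbb T^d\to\mathbb
T$ be continuous. The following conditions are equivalent:}

(i) \emph{$f\circ\varphi\in M_1^{weak}(\mathbb T^d)$ for every
$f\in A(\mathbb T)$;}

(ii) \emph{$\sup_{n\in\mathbb Z}\|e^{in\varphi}\|_{M_p}=
o(p^{3/2})$;}

(iii) \emph{$\varphi(t)=(\nu,t)+\psi((k,t))$, where
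$\nu,k\in\mathbb Z^d$ and $\psi$ is a real continuous
$2\pi$-periodic function with finitely many linear pieces on a
period.}

\quad

In particular, the self-homeomorphisms of the circle that carry
$A(\mathbb T)$ into $M_1^{weak}(\mathbb T)$ are exactly the
piecewise linear ones.

\quad

\begin{center}
\textbf{3. Preliminaries}
\end{center}

Throughout, $p\geq2$ and $1/p+1/q=1$. The letters $C$ and $c$ in
estimates denote positive absolute constants.

\quad

A. We have $\|m\|_{M_p}=\|m\|_{M_q}\geq\|m\|_{L^\infty}$. If
$|m|\leq K$ and (1) holds, then $\|m\|_{M_p}\leq CKp$ by the
Marcinkiewicz interpolation theorem. The class $M_1^{weak}$ is a
linear space and is preserved under multiplication by Fourier
transforms of measures. It contains the elementary functions.
Indeed, up to a modulation and a multiple of the identity, the
corresponding operators are multiples of the Hilbert transform, or
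of the discrete Hilbert transform, acting in one direction.

\quad

B. For a function $x$ on an Abelian group $\Gamma$, let $N_p(x)$
be its $M_p$ norm when $\Gamma$ is given the discrete topology:
$$
N_p(x)=\sup\bigg|\sum_{\gamma}x(\gamma)\widehat f(\gamma)
\widehat g(\gamma)\bigg|.
\eqno(2)
$$
The supremum is over trigonometric polynomials on the compact dual
group with $\|f\|_p\leq1$, $\|g\|_q\leq1$. This norm is invariant
under translations and multiplication by characters, and it does
not increase under pointwise limits. The indicator of a coset has
norm $1$. If $\pi\colon\Gamma'\to\Gamma$ is a homomorphism, then
$N_p(x\circ\pi)\leq N_p(x)$ (see [6, Appendix B]). Applying this
to the addition $\Gamma\times\Gamma\to\Gamma$ and testing on
tensor products, we get, for $f,g$ as in (2),
$$
N_p\bigg(\sum_\gamma\widehat f(\gamma)\widehat g(\gamma)\,
x(\cdot+\gamma)\bigg)\leq N_p(x).
\eqno(3)
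$$
By de Leeuw's theorems [20], $N_p(m)=\|m\|_{M_p(\mathbb R^d)}$ for
bounded continuous $m$, and a function on $\mathbb T^d$ has the
same $M_p$ norm as its periodic lift to $\mathbb R^d$. The norm of
$M_p(\mathbb R^d)$ does not increase under bounded pointwise
limits.

The Riesz product $R=\prod_{j=1}^n(1+\rho\cos\theta_j)$ on
$\mathbb T^n$, $0<\rho\leq1$, satisfies
$$
\|R\|_q\leq\|R\|_1^{1-2/p}\|R\|_2^{2/p}\leq\exp(n\rho^2/2p).
\eqno(4)
$$

\quad

C. We use two theorems of Lebedev and Olevskii, valid for
$2<p<\infty$. If $1_E\in M_p(\mathbb R^d)$, then $E$ differs from
an open set by a null set [17]. The indicators of the level sets
of a simple function are polynomials in that function. So every
simple $m\in M_p(\mathbb R^d)$ is equivalent to a function that is
locally constant on an open set of full measure.

If $\varphi\colon\mathbb R^d\to\mathbb T$ is continuous and
$\sup_n\|e^{in\varphi}\|_{M_p}<\infty$, then there is an open set
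of full measure on each component of which $\varphi$ is affine,
and the gradient of $\varphi$ takes finitely many values on this
set [18].

\quad

D. We need three classical facts from other areas.

\emph{Szeg\H o's theorem} [25]. If the coefficients of a power
series take finitely many values and its sum can be continued
analytically across an arc of the unit circle, then the
coefficients are eventually periodic.

\emph{Inverse semigroups} [4, Theorem 1.17, Lemma 1.18]. In a
semigroup, $t$ is called an inverse of $s$ if $sts=s$ and $tst=t$.
Suppose that every element has an inverse. Suppose also that
idempotents $e,f$ coincide whenever $ef=e$, $fe=f$, and whenever
$ef=f$, $fe=e$. Then inverses are unique, and
$(st)^{-1}=t^{-1}s^{-1}$.

\emph{Neumann's lemma} [21]. A group is not a finite union of
cosets of subgroups of infinite index.

\quad

E. Let $\beta\Gamma$ be the compact space of ultrafilters on an
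Abelian group $\Gamma$ (see [13]). For a simple function $x$ and
$u\in\beta\Gamma$ put
$$
x_a=x(\cdot+a),\qquad (ux)(\gamma)=\lim_{a\to u}x(\gamma+a).
$$
The operator $x\mapsto ux$ is linear, commutes with translations,
does not enlarge the range of $x$, and satisfies $N_p(ux)\leq
N_p(x)$. Let $\bar u$ be the image of $u$ under $a\mapsto-a$, and
let $uv$ be the ultrafilter given by the repeated limit of $a+b$,
first as $b\to v$ and then as $a\to u$. Then $(uv)x=u(vx)$ and
$\overline{uv}=\bar u\bar v$.

Write $u^1=u$, $u^{-1}=\bar u$, and let $u^0$ be the identity.
Given $x$ and $u_1,\ldots,u_n$, there is a function $M$ on
$\mathbb Z^n$ such that
$$
N_p(M)\leq N_p(x),\qquad
M(k)=(u_1^{k_1}\cdots u_n^{k_n}x)(0)\quad
\textrm{for } k\in\{-1,0,1\}^n.
\eqno(5)
$$
Indeed, choose $a_1,\ldots,a_n\in\Gamma$ in turn so that
$y(\gamma\pm a_j)=(u_j^{\pm1}y)(\gamma)$ for all points
$\gamma=\sum_{l<j}k_la_l$ and all functions
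$y=u_{j+1}^{k_{j+1}}\cdots u_n^{k_n}x$, where $k_l\in\{-1,0,1\}$.
These are finitely many conditions on $a_j$, each of which holds
on a set belonging to $u_j$. Now put $M(k)=x(\sum k_ja_j)$.

\quad

\begin{center}
\textbf{4. Proofs of the Theorems}
\end{center}

We begin with two lemmas. The first one produces the gain of a
factor $p$. The passage to many independent variables in its proof
is in the spirit of Bourgain [2], and estimate (6) is close to
Lata\l a's inequality [16] for sums of products of independent
variables.

\quad

\textsc{Lemma 1.} \emph{Let $x$ be a simple function on $\Gamma$
and $u,v\in\beta\Gamma$. Suppose that either $w_1\cdots w_rx=w_1x$
for all $r\geq1$ and all $w_1,\ldots,w_r\in\{u,\bar u,v,\bar v\}$,
or $w_1\cdots w_rx=w_rx$ for all such products. Then}
$$
N_p(ux-vx)\leq Cp^{-1}N_p(x).
$$

\quad

\emph{Proof.} The function in (3) satisfies the same hypothesis as
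$x$. So by (2) it suffices to estimate $|(ux-vx)(0)|$. Let $n$ be
the largest even integer not exceeding $p$. Take $M$ from (5) with
$u_j=u$ for odd $j$ and $u_j=v$ for even $j$. In the second case
of the hypothesis, reverse the order of the coordinates.

For $k\in\{-1,0,1\}^n\setminus\{0\}$, the value $M(k)$ depends
only on the sign of the first nonzero coordinate of $k$ and on the
parity of its index. Denote these values by $a_\pm$ for an odd
index and by $b_\pm$ for an even one. We have to estimate
$|a_+-b_+|$. Subtracting a constant from $M$, which at most
doubles its norm, we may assume that $a_++a_-=0$. Put
$$
\alpha=ia_+,\qquad \alpha'=i(b_+-b_-)/2,\qquad\beta=(b_++b_-)/2,
$$
so that $|a_+-b_+|\leq|\alpha|+|\alpha'|+|\beta|$.

Let $X_j=1+\cos\theta_j$. The multiplier $M$ sends $X_1\cdots X_n$
to $M(0)+F_n$, where $F_0=0$ and
$$
F_j=X_jF_{j-1}+
\begin{cases}
\alpha\sin\theta_j, & j\textrm{ odd},\\
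\beta\cos\theta_j+\alpha'\sin\theta_j, & j\textrm{ even}.
\end{cases}
$$
By (4), $\|F_n\|_1\leq3N_p(M)$. It remains to prove that
$$
\|F_n\|_1\geq cn(|\alpha|+|\alpha'|+|\beta|).
\eqno(6)
$$
Separating real and imaginary parts, we may assume that
$\alpha,\alpha',\beta$ are real and
$|\alpha|+|\alpha'|+|\beta|=1$.

For $g\in\mathbb R$ consider the function on $\mathbb T^2$
$$
T_g(\theta,\theta')=(1+\cos\theta')\big((1+\cos\theta)g+
\alpha\sin\theta\big)+\beta\cos\theta'+\alpha'\sin\theta'.
$$
Its mean is $g$, and it takes values of both signs. Indeed, if
$\beta\neq0$, it equals $-\beta$ at $\theta'=\pi$ and $\beta$ at
$(\pi,0)$. If $\beta=0$ and $\alpha'\neq0$, it changes sign as
$\theta'$ passes through $\pi$. If $\beta=\alpha'=0$, then
$T_g(\theta,0)$ changes sign as $\theta$ passes through $\pi$.
Hence $\Delta(g)=\|T_g\|_1-|g|$ is positive. It depends
continuously on $g,\alpha,\alpha',\beta$.

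Next, $\kappa=\int X_j^{1/2}<1$, and $|F_j|\leq X_j|F_{j-1}|+1$.
By induction, $\int|F_j|^{1/2}\leq(1-\kappa)^{-1}$. So
$|F_j|\leq4(1-\kappa)^{-2}$ on a set of measure at least $1/2$,
and by compactness $\Delta(F_j)\geq c$ on this set. For even $j$
we have $F_{j+2}=T_{F_j}(\theta_{j+1},\theta_{j+2})$, whence
$$
\|F_{j+2}\|_1-\|F_j\|_1=\int\Delta(F_j)\geq c/2.
$$
Summing over $j$, we obtain (6). The lemma is proved.

\quad

The test function in the next lemma is of the Rudin--Shapiro kind;
such functions were used by Fournier [8] in connection with
Paley's theorem. The link between Szeg\H o's theorem and
idempotents goes back to Helson [12].

\quad

\textsc{Lemma 2.} \emph{If $x$ is simple and $N_p(x)=o(p^{1/2})$,
then $u\bar uux=ux$ for every $u\in\beta\Gamma$.}

\quad

\emph{Proof.} Let $c_j=((u\bar u)^jux)(0)$, $j\geq0$. These
numbers lie in the range of $x$. It suffices to prove that
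$c_0=c_1$, since this can then be applied to all translates of
$x$.

Fix $w\geq2$, put $p=w^2$, and let $n\geq4w^2$. Take $M$ from (5)
with all $u_j=u$. Let $z_j=e^{i\theta_j}$, $\sigma=n^{-1/2}$,
$\tau=(1-\sigma^2)^{1/2}$, and let $\Phi$ be the upper right entry
of the unitary matrix
$$
\begin{pmatrix}\tau&\sigma z_1\\-\sigma\bar z_1&\tau\end{pmatrix}
\cdots
\begin{pmatrix}\tau&\sigma z_n\\-\sigma\bar z_n&\tau\end{pmatrix}.
$$
Then $|\Phi|\leq1$ and
$$
\Phi=\sum_j(-1)^j\sigma^{2j+1}\tau^{n-2j-1}
\sum_{l_1<\cdots<l_{2j+1}}z_{l_1}\bar z_{l_2}z_{l_3}\cdots
z_{l_{2j+1}}.
$$
On the frequencies of the inner sum, $M$ equals $c_j$. Let $R$ be
the Riesz product with $\rho=2wn^{-1/2}$. By (4), $\|R\|_q\leq
e^2$. Testing $M$ on $\Phi$ and $R$ gives
$$
\bigg|\sum_j(-1)^jc_j\binom n{2j+1}\Big(\frac wn\Big)^{2j+1}
\tau^{n-2j-1}\bigg|\leq e^2N_p(x).
$$
Let $n\to\infty$. We find that the entire function
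$$
\Psi(w)=\sum_{j\geq0}(-1)^jc_j\frac{w^{2j+1}}{(2j+1)!}
$$
satisfies $|\Psi(w)|\leq e^{5/2}N_{w^2}(x)=o(w)$ as $w\to+\infty$.

The Laplace transform of $\Psi$ is therefore analytic for
$\mathrm{Re}\,s>0$. For $s>1$ it equals $s^{-2}P(-s^{-2})$, where
$P(z)=\sum c_jz^j$. The mapping $s\mapsto-s^{-2}$ takes the right
half-plane conformally onto $\mathbb C\setminus[0,\infty)$. So $P$
has no singularity on the unit circle except possibly at $z=1$. By
Szeg\H o's theorem the sequence $c_j$ is eventually periodic.
Since the only possible pole of $P$ is $1$, it is eventually equal
to a constant $b$. Then $\Psi(w)-b\sin w$ is an odd polynomial
which is $o(w)$, and so it vanishes. Thus $c_j=b$ for all $j$. The
lemma is proved.

\quad

\emph{Proof of Theorem 1.} Suppose first that $\Gamma$ is
countable. Let $\mathcal N$ be the space of simple functions $x$
on $\Gamma$ with $N_p(x)=o(p^{1/2})$. The ultrafilters act on
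$\mathcal N$ and form a semigroup $\mathcal S$ of operators. The
operator $\bar u$ is conjugate to $u$ by the reflection
$x(\gamma)\mapsto x(-\gamma)$, so the bar is a well-defined
automorphism of $\mathcal S$. By Lemma 2, $\bar u$ is an inverse
of $u$ in $\mathcal S$. Note that if $x\in\mathcal N$ satisfies
the hypothesis of Lemma 1, then $ux=vx$, as we see by letting
$p\to\infty$.

\emph{Step 1: $\mathcal S$ is commutative.} Let $e\in\mathcal S$
be an idempotent. Then so is $\bar e$, and $e\bar ee=e$, $\bar
ee\bar e=\bar e$. Hence a product of factors $e,\bar e$ depends
only on its first and last factors. So for $x\in\mathcal N$ the
function $ex$ satisfies the first hypothesis of Lemma 1 with
$u=e$, $v=\bar e$. This gives $\bar ee=e$, and by applying the
bar, $e\bar e=\bar e$. Now every product of factors $e,\bar e$
equals its last factor, and Lemma 1 gives $e=\bar e$.

Let $e,f$ be idempotents with $ef=e$, $fe=f$. Every product of
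factors $e=\bar e$ and $f=\bar f$ equals its first factor, so
$e=f$ by Lemma 1. The case $ef=f$, $fe=e$ is the same, with the
last factor. By Section 3,\,D, $\bar u$ is the only inverse of
$u$, and $\overline{uv}=\bar v\bar u$. But also
$\overline{uv}=\bar u\bar v$. Thus $\mathcal S$ is commutative.

The remaining two steps adapt standard arguments on weakly almost
periodic functions and stable groups; cf. [10], [14].

\emph{Step 2: the orbit closure of $m$ is countable.} Let
$X=\{um:u\in\beta\Gamma\}$ with the topology of pointwise
convergence. It is compact and invariant under translations and
under $\mathcal S$. For fixed $u$ define $\Lambda_u(x)=(ux)(0)$,
$x\in X$. By Step 1,
$$
\Lambda_u(vm)=\lim_{a\to v}(um)(a),
$$
which is continuous in $v$. The mapping $v\mapsto vm$ is a
quotient mapping of $\beta\Gamma$ onto $X$, so $\Lambda_u$ is
continuous on $X$. Its values lie in the finite range of $m$, so
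it depends on finitely many coordinates. There are only countably
many such functions. Since $\Lambda_u(m_a)=(um)(a)$, the function
$\Lambda_u$ determines $um$. Thus $X$ is countable.

Consequently every $x\in X$ has a Cantor--Bendixson rank $r(x)$,
the last ordinal $\alpha$ such that $x$ belongs to the derived set
$X^{(\alpha)}$. Translations preserve the rank. The set
$X^{(\alpha)}$ is closed, and the points of rank $\alpha$ are
isolated in it. Hence, for $w\in\beta\Gamma$,
$$
r(wx)\geq r(x),\quad\textrm{and equality implies}\quad
\{a:x_a=wx\}\in w.
\eqno(7)
$$

\emph{Step 3.} We prove by transfinite induction on $r(um)$ that
every ultrafilter $u$ contains a set of the coset ring on which
$m$ is constant.

Put $y=um$ and $z=\bar uy$. By Lemma 2, $uz=y$. So (7) gives
$r(y)=r(z)$, and the set $D=\{a:z_a=y\}$ belongs to $u$. This set
is a coset of the subgroup $H=\{h:y_h=y\}$. Let
$$
E=\{a\in D:m(a)\neq y(0)\}.
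$$
Then $D\setminus E\in u$, and $m$ is constant on $D\setminus E$.

Consider any ultrafilter $v$ containing $E$. Both $v\bar v$ and
$u\bar v$ contain $H$. Therefore, by Step 1,
$$
y=v\bar vy=(u\bar v)(vm).
$$
If $r(vm)=r(y)$, then (7) gives $(vm)_h=y$ for some $h\in H$, and
so $vm=y$. This is impossible, since $(vm)(0)\neq y(0)$. Thus
$r(vm)<r(y)$. By the induction hypothesis, $v$ contains a set
$A_v$ of the coset ring on which $m$ is constant. The constant
differs from $y(0)$, because $A_v$ meets $E$. By compactness,
finitely many sets $A_v$ cover $E$, and $D\setminus E$ is obtained
by removing them from $D$. So $D\setminus E$ is in the coset ring,
and the induction is complete.

By compactness again, $\Gamma$ is covered by finitely many sets of
the coset ring on which $m$ is constant. This proves the theorem
for countable groups.

For an arbitrary $\Gamma$, we now know that the restriction of $m$
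to each countable subgroup has finite $M_\infty$ norm. These norms
are bounded, since countably many countable subgroups generate a
countable one. Each test in (2), with $p=\infty$, involves only a
countable subgroup. So $m$ is the Fourier transform of a measure,
and so are the indicators of its level sets. Cohen's theorem
applies. Theorem 1 is proved.

\quad

By a \emph{grid} in $\mathbb R^d$ we mean a finite union of sets
$\{t:\ell(t)\in\mathbb Z\}$, where the $\ell$ are real, affine and
nonconstant. A grid is a locally finite union of hyperplanes of
finitely many directions.

\quad

\textsc{Lemma 3.} \emph{Let $\Gamma'$ be an Abelian group, and let
$A$ belong to the coset ring of the discrete group $\mathbb
R^d\times\Gamma'$. If the projection of $A$ to $\mathbb R^d$ is
nowhere dense, then it lies in a grid. If, moreover, $d=1$ and
$\Gamma'$ is trivial, then $1_A$ is a finite linear combination of
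indicators of points and of progressions $b+h\mathbb Z$.}

\quad

\emph{Proof.} The set $A$ is a finite disjoint union of sets
$B=D\setminus(D_1\cup\cdots\cup D_r)$, where $D$ is a coset of a
subgroup $H$ and $D_j\subseteq D$ is a coset of a subgroup $H_j$.
Splitting $D$ into cosets of the intersection of those $H_j$ that
have finite index in $H$, we may assume that all the indices are
infinite. By Neumann's lemma there are $h_0,\ldots,h_r\in H$ that
are pairwise incongruent modulo each $H_j$. For $\gamma\in D$,
each $D_j$ contains at most one of the points $\gamma+h_l$, so one
of these points lies in $B$. Thus finitely many translates of $B$
cover $D$, and the projection of $D$ is nowhere dense. A nowhere
dense subgroup of $\mathbb R^d$ is annihilated by a nontrivial
continuous character, which proves the first assertion. In the
second case $D$ is a point or a progression, and the $D_j$ are
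points. The lemma is proved.

\quad

\emph{Proof of Theorem 2.} The implications
(iii)$\Rightarrow$(i)$\Rightarrow$(ii) are contained in
Section~3,\,A. We prove (ii)$\Rightarrow$(iii), first for
$\Gamma=\mathbb R^d$.

Call an ultrafilter on $\mathbb R^d$ \emph{generic} if it contains
all neighborhoods of $0$ and all sets of full measure. Call a
simple function \emph{regular} if it is locally constant on an
open set of full measure. Let $x$ be regular and $\omega$ generic.
Then $\omega x=x$ on that open set, and $\omega x$ is not affected
by changing $x$ on a null set. Hence $\omega\omega'x=\omega x$ for
all generic $\omega,\omega'$. Since $\bar\omega$ is generic too,
Lemma 1 gives
$$
N_p(\omega x-\omega'x)\leq Cp^{-1}N_p(x).
\eqno(8)
$$
As $\omega$ varies, the numbers $(\omega x)(\gamma)$ are exactly
the values that $x$ takes on a set of positive measure in every
neighborhood of $\gamma$. We call them the essential values at
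$\gamma$. Near a point with only one essential value, $x$ is
constant almost everywhere. Since $\mathbb R^d$ is connected, (8)
shows that
$$
\textrm{a regular $x$ with $N_p(x)=o(p)$ is constant almost
everywhere.}
\eqno(9)
$$

Let $m$ satisfy (ii). By Section 3,\,C, we may assume that $m$ is
regular. Let $\omega_0$ be generic. For every finite set $S$ there
is $t$ such that $m$ equals $(\omega_0m)(\gamma)$ in a
neighborhood of $\gamma+t$ for all $\gamma\in S$. Convolution with
a narrow probability density makes $m$ continuous, keeps its
values on $S+t$, and does not increase its norm. So
$N_p(\omega_0m)\leq\|m\|_{M_p}$ by Section 3,\,B. Replacing $m$ by
$\omega_0m$, we may assume that $N_p(m)=o(p^{3/2})$.

Let $F$ be the set of points at which $m$ has more than one
essential value. It is closed and null. For generic
$\omega,\omega'$ the function $J=\omega m-\omega'm$ vanishes off
$F$, and $N_p(J)=o(p^{1/2})$ by (8). By Theorem 1 and Lemma 3,
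$$
N_p(J)=O(1),\qquad\textrm{and the set $\{J\neq0\}$ lies in a grid.}
\eqno(10)
$$

\emph{Step 1: in each open ball $B$, the set $F$ is covered by
finitely many hyperplanes.} Put $\delta=4^{-d}/2$. Let $F_0$ be
the set of points $\gamma$ for which some level set of $m$
occupies a proportion between $\delta$ and $1-\delta$ of the cube
$\gamma+[-r,r]^d$ for all small $r$.

The set $F_0\subseteq F$ is dense in $F$. Indeed, if an open ball
meets $F$, then some level set $E$ has neither zero nor full
measure in it. The ball then contains two equal closed cubes, with
edges parallel to the axes, in which the proportions of $E$ are
above and below $1/2$. Sliding one to the other, we find a cube in
which the proportion is exactly $1/2$. Among its $2^d$ dyadic
subcubes, one has proportion at least $1/2$ and one at most $1/2$.
So it contains a cube of half its side in which the proportion is
again $1/2$. Continuing, we get nested cubes whose common point
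belongs to $F_0$.

Suppose that $F_0\cap B$ is not covered by finitely many
hyperplanes. Then we can choose, one after another, points
$\gamma_1,\gamma_2,\ldots$ in $F_0\cap B$ so that no hyperplane
contains more than $d$ of them. Let $V$ be the range of $m$. Let
$\mu_r$ be the distribution on $V^{\mathbb N}$ of the sequence
$(m(\gamma_k+t))_{k\geq1}$, where $t$ is uniform in $[-r,r]^d$,
and let $\mu$ be a weak limit point of $\mu_r$ as $r\to0$. For
every $k$,
$$
(\mu\times\mu)\{(y,y'):y_k\neq y_k'\}\geq\delta^2.
$$
By Fatou's lemma, the support of $\mu$ contains sequences $y,y'$
that differ in infinitely many places. For all $r$ and $n$ the set
$$
\{t\in[-r,r]^d: m(\gamma_k+t)=y_k,\ k\leq n\}
$$
has positive measure. So there is a generic $\omega$ with $(\omega
m)(\gamma_k)=y_k$ for all $k$. In the same way we find $\omega'$
for $y'$. Then $\omega m-\omega'm$ is nonzero at infinitely many
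$\gamma_k$, which contradicts (10). Since $F_0$ is dense in $F$,
the claim follows.

\emph{Step 2: the jump of $m$ is constant along each hyperplane.}
Fix a generic $\omega$ and put $J=\omega m-\bar\omega m$. Consider
any hyperplane $H=\{t:(a,t)=s\}$, where the normal $a$ is oriented
so that $\{t:(a,t)>0\}\in\omega$. Let $H'$ be the set of points of
$H$ near which $F$ is contained in $H$. By Step 1, $H'$ is open
and of full measure in $H$. Near a point of $H'$, the function $m$
is almost everywhere constant on each side of $H$, and $J$ equals
on $H$ the difference of these two constants. So the restriction
of $J$ to $H$ is regular. By (10) and (9), it equals a constant
$j_a(s)$ on $H'$. (For $d=1$ there is nothing to prove.)

\emph{Step 3.} By (10), the hyperplanes with nonzero jump are
among those of a single grid. In particular they have finitely
many directions. Fix a normal $a$ for one of these directions, and
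let $\omega_1$ be a generic ultrafilter of the subspace $a^\perp$.
By Step 2,
$$
(\omega_1J)(t)=j_a((a,t)),\qquad t\in\mathbb R^d.
$$
So $j_a$ is a simple function on $\mathbb R$ with $N_p(j_a)=O(1)$,
and its support is locally finite. By Theorem 1 and Lemma 3, it is
a finite linear combination of indicators of points and
progressions. Hence it is the function of jumps of a finite linear
combination $g_a$ of functions $\mathrm{sign}(s-b)$ and $\lfloor
(s-b)/h\rfloor$.

In any ball, the function $m(t)-\sum_ag_a((a,t))$ is almost
everywhere constant on each cell of a finite family of
hyperplanes, and it has no jumps across their facets. So it is
constant almost everywhere. Now substitute $\lfloor
s\rfloor=s-\{s\}$. The resulting affine term is bounded, hence
constant, and we obtain (iii).

If $\Gamma=\mathbb T^d$, we apply this argument to the periodic
lift of $m$. Each nonzero $j_a$ is then invariant under the group
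$2\pi(a,\mathbb Z^d)$. This group is discrete, because the support
of $j_a$ is locally finite. So $a$ can be taken to be a primitive
integer vector, $j_a$ is $2\pi$-periodic, and $g_a$ can be built
from the functions $\lfloor(s-b)/2\pi\rfloor$ alone. Theorem 2 is
proved.

\quad

\emph{Proof of Theorem 3.} (iii)$\Rightarrow$(i). Divide $\mathbb
T$ into arcs $I_j$, shorter than $\pi$, on which $\psi$ is linear.
Using a fixed smooth cutoff, we see that $e^{in\psi}$ agrees on
$I_j$ with a function whose norm in $A(\mathbb T)$ is bounded
independently of $n$. Summing the Fourier series of $f\in
A(\mathbb T)$, we obtain, almost everywhere,
$$
f\circ\varphi(t)=\sum_j1_{I_j}((k,t))\,g_j(t),\qquad
g_j\in A(\mathbb T^d).
$$
(We may assume that $k\neq0$.) Each $1_{I_j}((k,t))$ is a linear
combination of a constant and two elementary functions, so (i)
follows from Section 3,\,A.

(i)$\Rightarrow$(ii). The set of $f\in A(\mathbb T)$ for which
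$f\circ\varphi$ satisfies (1) with a given $K$ is closed, by
Fatou's lemma. By Baire's theorem one of these sets contains a
ball. Taking differences, we see that all $e^{in\varphi}$ satisfy
(1) with the same constant. Hence
$\sup_n\|e^{in\varphi}\|_{M_p}=O(p)$.

(ii)$\Rightarrow$(iii). Regard $\varphi$ as a periodic mapping
$\mathbb R^d\to\mathbb T$, and put
$K_p=\sup_n\|e^{in\varphi}\|_{M_p}$. By Section 3,\,C, $\varphi$
is affine on the components of an open set $U$ of full measure,
with finitely many gradients. For an affine $L\colon\mathbb
R^d\to\mathbb T$ let $E_L=\{t:\varphi(t)=L(t)\}$. In each
component of $U$, this closed set is either everything or null, so
$1_{E_L}$ is regular. Distinct $E_L$ have null intersection, and
countably many of them cover $U$. Since
$$
1_{E_L}=\lim_{n\to\infty}\frac1n\sum_{j=1}^ne^{ij(\varphi-L)},
$$
we have $\|1_{E_L}\|_{M_p}\leq K_p$. By Theorem 2, the jump of
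$1_{E_L}$ is constant along every hyperplane. The hyperplanes with
nonzero jump form a locally finite family $\mathcal H_L$, and
$1_{E_L}$ is almost everywhere constant on its cells.

We show that $\mathcal H=\bigcup_L\mathcal H_L$ is locally finite
as well. Only maps $L$ whose gradient is one of the finitely many
gradients of $\varphi$ contribute. Fix such a gradient $a$. Let
$x$ be the indicator of the graph of $\varphi$ in the discrete
group $\mathbb R^d\times\mathbb T$. It is the pointwise limit of
the averages of the functions $e^{ij\varphi(t)}e^{-ij\theta}$, so
$N_p(x)\leq K_p$.

Let $\omega$ be generic, and let $u$ be its image under
$t\mapsto(t,\langle a,t\rangle)$, where $\langle a,t\rangle$ is
the inner product reduced modulo $2\pi$. The cosets of the image
of this homomorphism are the graphs of the affine maps $L$ with
gradient $a$. On the graph of $L$, the function $x$ is the regular
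function $1_{E_L}$. So $x$, $u$ and $v=\bar u$ satisfy the first
hypothesis of Lemma 1, and $J=ux-\bar ux$ satisfies
$N_p(J)=o(p^{1/2})$. Moreover,
$$
J(t,L(t))=(\omega1_{E_L}-\bar\omega1_{E_L})(t).
$$
This vanishes for $t\in U$, and it is nonzero at almost every
point of each hyperplane in $\mathcal H_L$. By Theorem 1 and Lemma
3, all these hyperplanes lie in one grid. Thus $\mathcal H$ is
locally finite.

Each cell of $\mathcal H$ is now contained in a single $E_L$; call
$L$ the label of the cell. Let $H\in\mathcal H$. Since the jumps
are constant along $H$, all cells with a facet on $H$ have one
label $L$ on one side of $H$ and one label $L'\neq L$ on the
other. By continuity $L=L'$ on $H$, so $\nabla L-\nabla L'$ is a
nonzero normal to $H$.

Suppose that two hyperplanes of $\mathcal H$ cross. Choose a point
of their intersection such that every hyperplane of $\mathcal H$
through it contains the whole intersection. Near this point the
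cells are wedges. Take one wedge, bounded by $H_1\neq H_2$. The
opposite wedge is bounded by the same hyperplanes and lies on the
other side of each. So the difference of the gradients of their
labels is a nonzero normal to both $H_1$ and $H_2$, which is
impossible.

Thus the hyperplanes of $\mathcal H$ are parallel. If there are
none, then $\varphi$ is affine. Otherwise, since $\mathcal H$ is
periodic and locally finite, they have a primitive integer normal
$k$. Write a continuous real lift of $\varphi$ as
$(\nu,t)+\psi_0(t)$, with $\nu\in\mathbb Z^d$ and $\psi_0$
periodic. On each slab between consecutive hyperplanes, $\psi_0$
is affine and bounded, so it depends only on $(k,t)$. This gives
(iii). Theorem 3 is proved.

\quad

\begin{center}
\textbf{5. Remarks and Open Problems}
\end{center}

1. In none of the three theorems can $o$ be replaced by $O$. The
set $E=\{2^k:k\geq0\}$ is not in the coset ring of $\mathbb Z$.
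It is a Sidon set, so $\|1_E\|_{M_p}=O(p^{1/2})$ (see [23,
Sec.~5.7]).

Next, a function bounded by $1$ and constant on each dyadic
interval of $\mathbb R$ has $M_p$ norm at most $Cp^{3/2}$, by a
theorem of Tao and Wright [26]; see also Bourgain [3]. If it is
supported in $[-1,1]$, the same bound holds for its
$2\pi$-periodic extension. So the indicator of
$E=\bigcup_{k\geq1}(4^{-k},2\cdot4^{-k})$ shows that Theorem 2 is
sharp. For Theorem 3 take $\varphi(t)=\mathrm{mes}(E\cap(|t|,1))$,
$|t|\leq\pi$, which has infinitely many linear pieces. On
$[-\pi,\pi]$ we have
$e^{in\varphi}=1+m_0+e^{int}m_1+e^{-int}m_2$, where the $m_j$ are
bounded by $2$, supported in $[-1,1]$ and constant on dyadic
intervals.

2. By (9), a measurable simple function on $\mathbb R^d$ or
$\mathbb T^d$ with $\|m\|_{M_p}=o(p)$ is constant. Hence, if the
$M_p$ norms of an idempotent on these groups are of order
$p^\alpha$, then $\alpha=0$, $\alpha=1$ or $\alpha\geq3/2$. On a
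discrete group, $\alpha=0$ or $\alpha\geq1/2$.

3. Theorem 1 also strengthens Cohen's theorem on homomorphisms.
Let $\varphi\colon\Gamma_1\to\Gamma_2$ be a mapping of discrete
Abelian groups such that
$\sup_\chi\|\chi\circ\varphi\|_{M_p}=o(p^{1/2})$, where $\chi$
runs over the characters of $\Gamma_2$. The indicator of the graph
of $\varphi$ is the average of
$\chi(\varphi(\gamma_1))\overline{\chi(\gamma_2)}$ over $\chi$. So
the graph belongs to the coset ring, and $\varphi$ is piecewise
affine (see [23, Ch.~4]).

4. We have not obtained a description of $M_1^{weak}$ idempotents
on discrete groups, not even on $\mathbb Z$. It must involve more
than Hilbert transforms. For instance, for any
$A\subseteq\{0,1,2,\ldots\}$ the set $\{2^j(2n+1):j\in A,\
n\in\mathbb Z\}$ defines a martingale transform on $L^1(\mathbb
T)$, which is of weak type $(1,1)$.

5. Our proofs use compactness and give no estimates. It would be
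interesting to bound the number of elementary functions in Theorem
2 in terms of the weak type constant. Also, for a bounded set
$E\subset\mathbb R^d$ of positive measure, $d\geq2$, Theorem 2
excludes only $\|1_E\|_{M_p}=o(p^{3/2})$, whereas for a cube the
order is $p^d$. We do not know whether some bounded set has a
smaller order than the cube.

\quad

\begin{center}
\textbf{References}
\end{center}

\flushleft
\begin{enumerate}

\item A. Beurling, H. Helson, ``Fourier--Stieltjes transforms with
    bounded powers'', \emph{Math. Scand.}, 1 (1953), 120--126.

\item J. Bourgain, ``Some remarks on Banach spaces in which
    martingale difference sequences are unconditional'',
    \emph{Ark. Mat.}, 21 (1983), 163--168.

\item J. Bourgain, ``On the behavior of the constant in the
    Littlewood--Paley inequality'', in: \emph{Geometric Aspects of
    Functional Analysis}, Lecture Notes in Math., 1376, Springer,
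    1989, 202--208.

\item A. H. Clifford, G. B. Preston, \emph{The algebraic theory of
    semigroups}, Vol. I, Amer. Math. Soc., 1961.

\item P. J. Cohen, ``On a conjecture of Littlewood and idempotent
    measures'', \emph{Amer. J. Math.}, 82 (1960), 191--212.

\item R. E. Edwards, G. I. Gaudry, \emph{Littlewood--Paley and
    multiplier theory}, Springer, 1977.

\item C. Fefferman, ``The multiplier problem for the ball'',
    \emph{Ann. of Math.}, 94 (1971), 330--336.

\item J. J. F. Fournier, ``On a theorem of Paley and the
    Littlewood conjecture'', \emph{Ark. Mat.}, 17 (1979),
    199--216.

\item B. Green, T. Sanders, ``A quantitative version of the
    idempotent theorem in harmonic analysis'', \emph{Ann. of
    Math.}, 168 (2008), 1025--1054.

\item A. Grothendieck, ``Crit\`eres de compacit\'e dans les
    espaces fonctionnels g\'en\'eraux'', \emph{Amer. J. Math.}, 74
    (1952), 168--186.

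\item K. E. Hare, I. Klemes, ``On permutations of lacunary
    intervals'', \emph{Trans. Amer. Math. Soc.}, 347 (1995),
    4105--4127.

\item H. Helson, ``Note on harmonic functions'', \emph{Proc. Amer.
    Math. Soc.}, 4 (1953), 686--691.

\item N. Hindman, D. Strauss, \emph{Algebra in the Stone--\v Cech
    compactification}, de Gruyter, 1998.

\item E. Hrushovski, A. Pillay, ``Weakly normal groups'', in:
    \emph{Logic Colloquium '85}, North-Holland, 1987, 233--244.

\item S. Kwapie\'n, A. Pe\l czy\'nski, ``Absolutely summing
    operators and translation invariant spaces of functions on
    compact abelian groups'', \emph{Math. Nachr.}, 94 (1980),
    303--340.

\item R. Lata\l a, ``$L_1$-norm of combinations of products of
    independent random variables'', \emph{Israel J. Math.}, 203
    (2014), 295--308.

\item V. Lebedev, A. Olevskii, ``Idempotents of Fourier multiplier
    algebra'', \emph{Geom. Funct. Anal.}, 4 (1994), 539--544.

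\item V. V. Lebedev, A. M. Olevskii, ``$L^p$-Fourier multipliers
    with bounded powers'', \emph{Izv. Math.}, 70:3 (2006),
    549--585.

\item V. Lebedev, A. Olevskii, ``Homeomorphic changes of variable
    and Fourier multipliers'', \emph{J. Math. Anal. Appl.}, 481:2
    (2020), 123502; arXiv:1803.02177.

\item K. de Leeuw, ``On $L_p$ multipliers'', \emph{Ann. of Math.},
    81 (1965), 364--379.

\item B. H. Neumann, ``Groups covered by permutable subsets'',
    \emph{J. London Math. Soc.}, 29 (1954), 236--248.

\item P. Ohrysko, ``A proof of Kahane's conjecture in the Wiener
    algebra'', arXiv:2610.14981 (2026).

\item W. Rudin, \emph{Fourier analysis on groups}, Interscience,
    1962.

\item P. Sj\"ogren, P. Sj\"olin, ``Littlewood--Paley
    decompositions and Fourier multipliers with singularities on
    certain sets'', \emph{Ann. Inst. Fourier}, 31 (1981),
    157--175.

\item G. Szeg\H o, ``\"Uber Potenzreihen mit endlich vielen
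    verschiedenen Koeffizienten'', \emph{Sitzungsber. Preuss.
    Akad. Wiss.}, 1922, 88--91.

\item T. Tao, J. Wright, ``Endpoint multiplier theorems of
    Marcinkiewicz type'', \emph{Rev. Mat. Iberoamericana}, 17
    (2001), 521--558.

\end{enumerate}

\end{document}
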